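\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[dvipsnames]{xcolor}
\usepackage[parfill]{parskip}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\T}{\intercal}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\demph}[1]{\emph{{\color{RoyalBlue}#1}}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\dist}{dist}

\title{Approximate Hidden Convexity: A Second-Order Perspective on Linear Inverse Spectral Problems}
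\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A linear program over matrices with prescribed eigenvalues or singular values has a natural convex relaxation, which is exact when the constraints are few or specially structured. We determine how far from exact it can be in general. For every spectrum, every dimension and any $k$ constraint matrices of operator norm at most one, each point of the relaxation can be rounded with additive error $O(\sqrt{\log k})$ times the width of the spectrum. Dimension counting gives only $O(\sqrt k)$. Local search attains our bound, and no polynomial-time algorithm improves its order unless $\mathrm{NP}\subseteq\mathrm{BPP}$. On the Stiefel manifold of $n\times m$ matrices, and away from the boundary of the relaxation, we show that the error stays bounded for as many as $nm$ constraints. This is an analog of Spencer's discrepancy theorem for the orthogonal group. The same method shows that every $n$-dimensional subspace of $\R^p$ or $\C^p$ has an orthonormal basis with entries $O(1/\sqrt n)$. As a consequence, homogeneous polynomials on the sphere of $\C^d$ have orthonormal bases that are bounded uniformly in the degree, for every $d$. Bourgain had proved this for $d\le3$.
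\end{abstract}

\section{Introduction}

A nonconvex problem has hidden convexity when it can be replaced by a convex problem without changing its value. Theorems of this kind are valuable, but their hypotheses tend to be restrictive. Chandrasekaran, Duff, Rodriguez and Shu \cite{CDRS} recently traced many of them to one topological source: if a maximizer of the Lagrangian can be chosen continuously in the multipliers, then the optimal value function is concave. Their principal examples are linear inverse spectral problems whose constraint matrices span a noncrossing subspace. For symmetric matrices this hypothesis is generic with one constraint, but not with two. The first future direction proposed in \cite{CDRS} is to control the quality of the relaxation when exactness is lost.

In this paper, we do so for all linear inverse spectral problems, with no hypothesis on the subspace. We replace the continuity of the maximizers by a property of the other critical points of the Lagrangian. A critical point that is far from optimal has many directions of upward curvature, and no single constraint can be sensitive to more than a small share of them. Moving in a random one of these directions improves the Lagrangian while hardly disturbing the constraints.

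\subsection{Preliminaries and Main Result}

Throughout, $\cM$ is one of two sets. The first is $\cM_\lambda$, the real symmetric $n\times n$ matrices with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. The second is $\cM^{(n,m)}_\sigma$, the real $n\times m$ matrices with singular values $\sigma_1\ge\dots\ge\sigma_m$, where $m\le n$. The \demph{width} of $\cM$ is $w=\lambda_1-\lambda_n$ in the first case and $w=\sigma_1$ in the second.

Matrices $A_0,\dots,A_k$ define a linear map $f$ with coordinates $f_i(X)=\ip{A_i}{X}$. The associated \demph{linear inverse spectral problem} and its convex relaxation are
\begin{align}
V_f(c)&=\max\{f_0(X): f_1(X)=c_1,\dots,f_k(X)=c_k,\ X\in\cM\},\tag{opt-Main}\label{eq:opt}\\
\widehat V_f(c)&=\max\{f_0(X): f_1(X)=c_1,\dots,f_k(X)=c_k,\ X\in\conv\cM\}.\tag{cr-Main}\label{eq:cr}
\end{align}
The second problem is a semidefinite program \cite{SSS}. We scale each $A_i$ to have operator norm $\|A_i\|\le1$. A coordinate of $f$ can then range over an interval of length of order $wn$. Our first theorem says that the defect of convexity of $f(\cM)$ does not depend on $n$ at all.

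\begin{theorem}\label{thm:main}
Suppose that $\|A_i\|\le1$ for $i=0,\dots,k$. For every $\bar X\in\conv\cM$ there is an $X\in\cM$ with
\[
\|f(X)-f(\bar X)\|_\infty\le w\left(2+4\sqrt{\ln(2k+2)}\right).
\]
\end{theorem}

We prove this in Section~\ref{sec:proof-main}. Taking $\bar X$ optimal for \eqref{eq:cr} gives the following.

\begin{corollary}
Let $\epsilon$ be the bound in Theorem~\ref{thm:main}. Whenever \eqref{eq:cr} is feasible, there is a $c'$ with $\|c'-c\|_\infty\le\epsilon$ and $V_f(c')\ge\widehat V_f(c)-\epsilon$.
\end{corollary}

\begin{example}[Fair principal component analysis]
Given the covariance matrices $A_i$ of $k$ groups, one seeks a rank-$d$ orthogonal projector $P$ for which every $\ip{A_i}{P}$ is large \cite{TSSMV}. Here $w=1$. By Theorem~\ref{thm:main}, any solution of the relaxation can be rounded so that group $i$ loses only $O(\sqrt{\log k})\|A_i\|$. For matrices of norm one, the worst-case additive guarantee in \cite{TSSMV} is of order $\sqrt k$.
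\end{example}

\subsection{Stiefel Manifold Optimization}

The Stiefel manifold $\St^{n,m}=\{X\in\R^{n\times m}:X^\T X=I\}$ is the case $\sigma=(1,\dots,1)$. Its convex hull is the unit ball of the operator norm. The relaxation is exact for all instances when $k\le n-m$ \cite{SX,CDRS}, which allows no constraints at all on the orthogonal group. Our second theorem shows that approximate convexity persists, with no logarithm, until the number of constraints reaches the number of variables.

\begin{theorem}\label{thm:stiefel}
Let $A_0,\dots,A_k\in\R^{n\times m}$ satisfy $\|A_i\|\le1$, let $0<\delta\le1$, and put $q=\max\{2,\ln\frac{k+1}{nm}\}$. For every $\bar X$ with $\|\bar X\|\le1-\delta$ there is an $X\in\St^{n,m}$ with
\[
\|f(X)-f(\bar X)\|_\infty\le\frac{700}{\delta}\sqrt{\frac{qm}{n}}.
\]
\end{theorem}

We prove this in Section~\ref{sec:stiefel}. In particular, for any $n^2$ matrices of operator norm at most one, some orthogonal matrix $U$ has $|\ip{A_i}{U}|\le1000$ for all $i$. For a Haar-random $U$, the maximum can be of order $\sqrt{\log n}$. The improvement is of the same kind as in Spencer's theorem on sign vectors \cite{Spencer}.

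A positive constant is needed. If $n$ is a power of two, then $\R^{n\times n}$ has an orthogonal basis consisting of $n^2$ signed permutation matrices $A_i$. Parseval's identity gives $\max_i|\ip{A_i}{U}|\ge1$ for every orthogonal $U$.

\subsection{Flat Matrices and Uniformly Bounded Bases}

The proof of Theorem~\ref{thm:stiefel} also handles constraints of rank one, at their natural scale. Let $\F$ be $\R$ or $\C$. We use the word `unitary' for both fields.

\begin{theorem}\label{thm:flat}
Let $B\in\F^{p\times n}$ and $C\in\F^{n\times p'}$ have operator norm at most one. There is a unitary $U\in\F^{n\times n}$ such that every entry of $BUC$ has modulus at most $1400/\sqrt n$. In particular, every $n$-dimensional subspace of $\F^p$ has an orthonormal basis whose entries have modulus at most $1400/\sqrt n$.
\end{theorem}

This result applies to a problem in complex analysis. Bourgain showed that the homogeneous polynomials of degree $N$ on the unit sphere of $\C^d$ have an orthonormal basis bounded uniformly in $N$, first for $d=2$ \cite{Bou85} and later for $d=3$ \cite{Bou16}. Shiffman \cite{Shiffman} considered the same question for sections of positive line bundles, and found bounded orthonormal systems containing a positive fraction of a basis. Marzo and Ortega-Cerd\`a \cite{MOC} raised the fraction to $1-\varepsilon$, with a bound depending on $\varepsilon$. To our knowledge, the existence of a full basis was open for $d\ge4$ and for general bundles.

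\begin{corollary}\label{cor:bases}
Let $L$ be an ample line bundle on a compact connected complex manifold $Y$. Fix a smooth Hermitian metric on $L$ and a smooth volume form on $Y$. There is a constant $C$ such that, for every $N\ge1$, the space $H^0(Y,L^N)$ has an orthonormal basis of sections with $\sup_Y|s|\le C$.

In particular, for every $d$, the Hardy space of the unit ball of $\C^d$ has a uniformly bounded orthonormal basis consisting of homogeneous polynomials.
\end{corollary}

We prove both statements in Section~\ref{sec:bases}.

\subsection{Algorithms and Lower Bounds}

Each of our matrices is obtained by minimizing an explicit convex function over the orbit. The proofs use only local optimality conditions of order two. For Theorem~\ref{thm:main}, we turn this into an algorithm.

\begin{theorem}\label{thm:alg}
Suppose that $\|A_i\|\le1$ for all $i$. Given $y\in\conv f(\cM)$, a second-order descent method finds an $X\in\cM$ with
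\[
\|f(X)-y\|_\infty\le w\left(5+4\sqrt{\ln(2k+2)}\right)
\]
in a number of steps polynomial in $n$ and $k$. Each step computes a gradient, a Hessian, an extreme eigenvector and a matrix exponential.
\end{theorem}

The order $\sqrt{\log k}$ cannot be improved, either by a better analysis or by a different algorithm.

\begin{theorem}\label{thm:hard}
There is a constant $c>0$ with the following properties. Let $n$ be even, and let $\cM$ be either $O(n)$ or the set of symmetric matrices with eigenvalues $1$ and $-1$, each of multiplicity $n/2$. Consider instances with $\|A_i\|\le1$ and $k+1=n^4$.
\begin{enumerate}
\item For infinitely many $n$, there is an instance and an $\bar X\in\frac12\conv\cM$ such that $\|f(X)-f(\bar X)\|_\infty\ge c\sqrt{\ln k}$ for all $X\in\cM$.
\item Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no polynomial-time algorithm finds an $X\in\cM$ with $\|f(X)-y\|_\infty<c\sqrt{\ln k}$, even when $y$ is promised to lie in $f(\cM)$.
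\end{enumerate}
\end{theorem}

Section~\ref{sec:alg} contains the proofs.

\subsection{Related Work}

Exact results for linear inverse spectral problems are collected and unified in \cite{CDRS}, and exactness for quadratic objectives under a spectral gap condition is studied in \cite{TKLL}. In general, these problems are NP-hard \cite{SX,LLT}. Our reduction encodes signs in diagonal orthogonal matrices, as is done in \cite{LLT}.

The standard way to round with $k$ constraints is the dimension count of Barvinok \cite{Bar95} and Pataki \cite{Pataki}, which leaves $O(\sqrt k)$ fractional eigenvalues. The closest earlier result that we know is the iterative rounding theorem of Tantipongpipat, Samadi, Singh, Morgenstern and Vempala \cite{TSSMV}, for the convex hull of projectors. Its error is a sum of up to about $\sqrt{2k}$ singular values of an average of constraint matrices. Unlike ours, their method loses nothing in the objective. For positive semidefinite quadratic forms there are also multiplicative and entropic notions of approximate convexity \cite{SYZ,Bar14}, which do not impose a prescribed spectrum of high rank.

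Averaging the Hessian over random tangent directions was used by Mei, Misiakiewicz, Montanari and Oliveira \cite{MMMO} to compare local optima with a semidefinite relaxation. We use that idea throughout.

Section~\ref{sec:stiefel} also draws on discrepancy theory. Freezing the constraints that are nearly violated is the basis of the walk of Lovett and Meka \cite{LM}. Moving barriers were used by Batson, Spielman and Srivastava \cite{BSS}, and barrier or regularized potentials give proofs of Spencer's theorem in \cite{BLV,PV}. Bansal and Jiang \cite{BJ} control a separate potential for each column. These discrepancy algorithms fix signs a few at a time. For orthogonal matrices, fixing directions one after another leaves a small final block in which there is little freedom. We avoid that block by working on the group from the start. Our problem is distinct from the matrix Spencer problem, where the unknowns are signs and the error is a matrix.

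\subsection{Notation}

We write $\ip AB=\operatorname{Re}\tr(A^*B)$ and $[A,B]=AB-BA$. The Frobenius norm is $\|\cdot\|_F$, and $t_+=\max\{t,0\}$. A point $X\in\cM$ is \demph{second-order critical} for a smooth function $\Psi$ if $(\Psi\circ c)'(0)=0$ and $(\Psi\circ c)''(0)\ge0$ for every smooth curve $c$ in $\cM$ with $c(0)=X$. Every local minimizer has this property. We have not tried to optimize constants.

\section{Convexity and Curvature}\label{sec:curvature}

This section proves Theorem~\ref{thm:main}. In Section~\ref{sec:model}, we put the two kinds of orbit in a common form. In Section~\ref{sec:curves}, we construct curves that witness the suboptimality of a critical point of the Lagrangian. Section~\ref{sec:proof-main} applies them to a smoothed maximum of the constraint violations.

\subsection{A Common Model}\label{sec:model}

For $\cM_\lambda$, let $\nu=n$, let $\cV$ be the symmetric matrices, and let $\fg$ be the skew-symmetric matrices. For $\cM_\sigma^{(n,m)}$, let $\nu=n+m$ and $J=\Diag(I_n,-I_m)$, and identify a matrix $X$ with its dilation $\left(\begin{smallmatrix}0&X\\X^\T&0\end{smallmatrix}\right)$. In this case we set
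\[
\cV=\{Y=Y^\T: JYJ=-Y\},\qquad \fg=\{K=-K^\T: JKJ=K\}.
\]
In both cases, for $X\in\cM$ and $K\in\fg$, the curve $e^{sK}Xe^{-sK}$ lies in $\cM$. Its first two derivatives at $0$ are $[K,X]$ and $[K,[K,X]]$.

In this model, $w$ denotes the difference between the largest and smallest eigenvalues of a point of $\cM$. Dilation preserves operator norms and doubles inner products, and it makes this difference equal to $2\sigma_1$. It is therefore enough to prove Theorems~\ref{thm:main} and~\ref{thm:alg} in the model. We may assume that $w>0$.

For $X,Z\in\cV$ we have $[X,Z]\in\fg$ and $\ip Z{[K,X]}=-\ip{[X,Z]}K$. Thus $X$ is a critical point of $\ip Z\cdot$ on $\cM$ exactly when $X$ and $Z$ commute.

\subsection{Curves Through a Critical Point}\label{sec:curves}

One should think of $Z$ as $\sum_it_iA_i$, so that $\ip Z\cdot$ is the Lagrangian. The next lemma bounds its deficit at a critical point by a sum of second derivatives. The corresponding first derivatives are small for all constraints at once.

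\begin{lemma}\label{lem:curves}
Suppose that $X\in\cM$ and $Z\in\cV$ commute. There are finitely many $K_l\in\fg$, with $\sum_l\|K_l\|_F^2\le\nu^2$, such that
\begin{align}
\sum_l\ip Z{[K_l,[K_l,X]]}&\ge\max_{Y\in\cM}\ip Z{Y-X}-2w\|Z\|,\label{eq:gain}\\
\sum_l\ip A{[K_l,X]}^2&\le4w^2\|A\|^2\qquad\text{for all }A\in\cV.\label{eq:variance}
\end{align}
\end{lemma}

\begin{proof}
Choose a common orthonormal eigenbasis $e_1,\dots,e_\nu$, with eigenvalues $x_1\ge\dots\ge x_\nu$ for $X$ and $z_1,\dots,z_\nu$ for $Z$. In the singular value case, $J$ exchanges the joint eigenspaces belonging to $(x,z)$ and $(-x,-z)$. We may then choose the basis so that $Je_a=\pm e_{a'}$, where $a\mapsto a'$ is an involution that fixes only indices in the joint kernel.

Put $g_j=x_j-x_{j+1}$, so that $\sum_jg_j=w$. Let $T_j$ be a set of $j$ indices with the largest values of $z$, and define
\[
I_j=\{1,\dots,j\}\setminus T_j,\qquad O_j=T_j\setminus\{1,\dots,j\},\qquad r_j=|I_j|=|O_j|.
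\]
For $Y\in\cM$, Fan's trace inequality gives $\ip ZY\le\sum_ax_az_a^\downarrow$, where $z^\downarrow$ is the decreasing rearrangement of $z$. Summation by parts now yields
\begin{equation}\label{eq:layers}
\max_{Y\in\cM}\ip Z{Y-X}\le\sum_j\frac{g_j}{r_j}\sum_{a\in I_j}\sum_{b\in O_j}(z_b-z_a),
\end{equation}
where we keep only those $j$ with $g_jr_j>0$. For each triple $(j,a,b)$ in this sum, $g_j\le x_a-x_b\le w$.

For a skew-symmetric $K$, written in the basis $(e_a)$, we have
\begin{equation}\label{eq:hessian}
\ip Z{[K,[K,X]]}=-\ip{[K,Z]}{[K,X]}=2\sum_{a<b}(x_a-x_b)(z_b-z_a)K_{ab}^2.
\end{equation}
To the triple $(j,a,b)$ we attach the matrix
\[
K=\left(\frac{g_j}{2r_j(x_a-x_b)}\right)^{1/2}(e_ae_b^\T-e_be_a^\T).
\]
It satisfies $\|K\|_F^2\le1/r_j$, and
\[
\ip Z{[K,[K,X]]}=\frac{g_j}{r_j}(z_b-z_a),\qquad
\ip A{[K,X]}^2=\frac{2g_j}{r_j}(x_a-x_b)A_{ab}^2.
\]
Each row of $A$ has Euclidean norm at most $\|A\|$, so $\sum_{a\in I_j}\sum_{b\in O_j}A_{ab}^2\le r_j\|A\|^2$. Summing over the triples proves the lemma in the eigenvalue case, with $2w^2$ in place of $4w^2$.

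In the singular value case, discard the triples with $b=a'$. There are at most $r_j$ of these for each $j$, so together they contribute at most $2w\|Z\|$ to \eqref{eq:layers}. For every other triple, replace $K$ by $(K+JKJ)/\sqrt2\in\fg$. The two summands occupy different entries, since $x_a\ne x_b$ and $b\ne a'$. Conjugation by $J$ negates each of $X$, $Z$ and $A$. Hence the replacement preserves both $\|K\|_F$ and the value of \eqref{eq:hessian}, and it doubles $\ip A{[K,X]}^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof-main}

Let $h=2k+2$, and let $B_1,\dots,B_h$ be the matrices $\pm A_i$. Define
\begin{equation}\label{eq:softmax}
\Psi(X)=\frac1\beta\ln\sum_{i=1}^h\exp\big(\beta\ip{B_i}{X-\bar X}\big),\qquad\beta=\frac{\sqrt{\ln h}}{2w}.
\end{equation}
This function is convex, and $\Psi(X)\ge\|f(X)-f(\bar X)\|_\infty$. At each $X$ there is a probability vector $p$ such that
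\[
\nabla\Psi(X)=\sum_ip_iB_i,\qquad\nabla^2\Psi(X)[Y,Y]\le\beta\sum_ip_i\ip{B_i}Y^2.
\]

Let $X$ be any second-order critical point of $\Psi$ on $\cM$, such as a minimizer. Put $Z=-\nabla\Psi(X)$, so that $\|Z\|\le1$. The first-order condition says that $X$ and $Z$ commute. The second-order condition gives
\begin{equation}\label{eq:second}
\ip Z{[K,[K,X]]}\le\beta\sum_ip_i\ip{B_i}{[K,X]}^2\qquad\text{for all }K\in\fg.
\end{equation}
Summing \eqref{eq:second} over the matrices from Lemma~\ref{lem:curves}, we find that $\ip Z{Y-X}\le2w+4\beta w^2$ for all $Y\in\cM$. By linearity, this also holds for $Y=\bar X$. Convexity of $\Psi$ then gives
\[
\Psi(X)\le\Psi(\bar X)+\ip Z{\bar X-X}\le\frac{\ln h}\beta+2w+4\beta w^2=w\left(2+4\sqrt{\ln h}\right).\qquad\qed
\]

\section{Constant Error on the Stiefel Manifold}\label{sec:stiefel}

We will deduce Theorems~\ref{thm:stiefel} and~\ref{thm:flat} from one statement about unitary matrices. To remove the logarithm, we need random directions in which the nearly violated constraints move less than the others. Section~\ref{sec:damped} constructs such directions, provided that these constraints do not crowd any one row or column direction. Section~\ref{sec:barrier} gives a potential that enforces this proviso.

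For $A_1,\dots,A_k\in\F^{n\times n}$ and weights $\theta\in\R^k_{\ge0}$, define the \demph{load}
\[
\Lambda(\theta)=\max\left\{\Big\|\sum_i\theta_iA_iA_i^*\Big\|,\ \Big\|\sum_i\theta_iA_i^*A_i\Big\|\right\}.
\]

\begin{definition}
A finite array of numbers $\alpha_{gi}\ge0$ \demph{dominates} $A_1,\dots,A_k$ if $\Lambda(\theta)\le\max_g\sum_i\alpha_{gi}\theta_i$ for all $\theta\ge0$. We call the indices $g$ \demph{groups}.
\end{definition}

For example, a single group with $\alpha_i=\|A_i\|^2$ always dominates.

\begin{theorem}\label{thm:unitary}
Let $q\ge2$, $0<\delta\le1$ and $\delta n\ge12$. Suppose that $\alpha$ dominates $A_1,\dots,A_k$, and set
\[
\rho_i=\frac{\|A_i\|_F^2}{n},\qquad\mu_g=\frac1{n^2}\sum_i\alpha_{gi}\,\rho_i^{\,q-1}.
\]
Assume that $\max_g\mu_g\le e^q$ and $\sum_g\mu_g\le ne^q$. Then for every $\bar X\in\F^{n\times n}$ with $\|\bar X\|\le1-\delta$, there is a unitary $U$ with
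\[
|\ip{A_i}{U-\bar X}|\le\frac{700\sqrt q}{\delta}\qquad\text{for all }i.
\]
\end{theorem}

For the rest of this section we put $r=\lfloor\delta n/4\rfloor$. Note that $r\ge3$ and $n/r\le16/(3\delta)$.

\subsection{Damped Random Rotations}\label{sec:damped}

The following lemma damps two families of linear forms. The first consists of the constraints, and its cost is measured by the load. The second consists of combinations of the constraints, and its cost is measured after the first family has been damped.

\begin{lemma}\label{lem:damped}
Let $U$ be unitary, let $S$ be Hermitian, and let $\|W\|\le1-\delta$. Fix numbers $\theta_i>0$, $\eta_g>0$ and $c_{gi}\ge0$, and put $\omega_i=\min\{2\|A_i\|_F^2,1/\theta_i\}$. Suppose that
\begin{equation}\label{eq:budget}
\Lambda(\theta)\le\frac r{16},\qquad\sum_g\eta_g\Big(\sum_ic_{gi}\sqrt{\omega_i}\Big)^2\le\frac r8.
\end{equation}
Then there is a random skew-Hermitian matrix $K$ such that the variables $Y_i=\ip{A_i}{UK}$ satisfy
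\[
\E Y_i^2\le\omega_i,\qquad\E\Big(\sum_ic_{gi}Y_i\Big)^2\le\frac1{\eta_g},
\]
and such that
\[
-\E\ip S{K^2}\ge\frac r8\ip S{I-W}.
\]
\end{lemma}

\begin{proof}
\emph{The target.} Let $s_1\ge\dots\ge s_n$ be the eigenvalues of $S$, with orthonormal eigenvectors $e_a$. Put
\[
\tau=(-s_r)_+,\qquad t_a=(s_a-\tau)_+,\qquad T=\sum_at_a.
\]
Let $S_+$ and $S_-$ be the positive and negative parts of $S$. We claim that
\begin{equation}\label{eq:target}
\ip S{I-W}\le(2-\delta)\tr S_+-\delta\tr S_-\le2T.
\end{equation}
The first inequality follows from $|\ip SW|\le(1-\delta)(\tr S_++\tr S_-)$. If $\tau=0$, then $\tr S_+=T$ and the second is clear. If $\tau>0$, then fewer than $r$ eigenvalues are positive, and at least $n/2$ are at most $-\tau$. Hence $\tr S_+\le T+r\tau$ and $\tr S_-\ge n\tau/2$. Since $2r\le\delta n/2$, the claim follows. If $T=0$ we can take $K=0$, so assume that $T>0$.

\emph{The directions.} The set $\mathcal I=\{a:s_a\ge-\tau\}$ has at least $r$ elements, and it contains every $a$ with $t_a>0$. Let $\mathcal P$ be the set of pairs $a<b$ in $\mathcal I$ with $t_a+t_b>0$. Each such pair satisfies $s_a+s_b\ge t_a+t_b$. For $\xi\in\R^{\mathcal P}$, define
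\[
K(\xi)=\sum_{(a,b)\in\mathcal P}\xi_{ab}(e_ae_b^*-e_be_a^*).
\]
Let $D$ be the diagonal operator on $\R^{\mathcal P}$ with entries $t_a+t_b$. Then
\begin{equation}\label{eq:D}
-\ip S{K(\xi)^2}=\sum_{(a,b)\in\mathcal P}(s_a+s_b)\xi_{ab}^2\ge\xi^\T D\xi.
\end{equation}
We also have $\tr D=(|\mathcal I|-1)T\ge(r-1)T$ and $\|D\|\le T$.

Write $\ip{A_i}{UK(\xi)}=v_i^\T\xi$. If $\hat A$ is the matrix of $U^*A_i$ in the basis $(e_a)$, then $(v_i)_{ab}=\operatorname{Re}(\hat A_{ab}-\hat A_{ba})$. Therefore $\|v_i\|^2\le2\|A_i\|_F^2$, and
\[
v_i^\T Dv_i\le2\sum_at_a\big(\|A_i^*Ue_a\|^2+\|A_ie_a\|^2\big).
\]
For $N_1=\sum_i\theta_iv_iv_i^\T$, this gives $\tr(DN_1)\le4T\Lambda(\theta)\le rT/4$.

\emph{The covariance.} Put $y_g=\sum_ic_{gi}v_i$ and $N_2=\sum_g\eta_gy_gy_g^\T$, and define
\[
\Sigma_1=(I+N_1)^{-1},\qquad\Sigma_2=(I+N_1+N_2)^{-1}.
\]
We take $K=K(\xi)$, where $\xi$ is a centered Gaussian vector with covariance $\Sigma_2$.

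If $\Sigma^{-1}\succeq\eta vv^\T$, then $v^\T\Sigma v\le1/\eta$. Together with $\Sigma_2\preceq\Sigma_1\preceq I$, this gives
\[
v_i^\T\Sigma_2v_i\le v_i^\T\Sigma_1v_i\le\omega_i,\qquad y_g^\T\Sigma_2y_g\le1/\eta_g.
\]
These are the two variance bounds.

For the last assertion, we use $(I+N)^{-1}\succeq I-N$ for $N\succeq0$. Applying it to $N_1$ and to $\Sigma_1^{1/2}N_2\Sigma_1^{1/2}$ gives
\[
\Sigma_2\succeq\Sigma_1-\Sigma_1N_2\Sigma_1\succeq I-N_1-\Sigma_1N_2\Sigma_1.
\]
Since $\Sigma_1^2\preceq\Sigma_1$, the triangle inequality and \eqref{eq:budget} show that
\[
\tr(D\Sigma_1N_2\Sigma_1)\le T\sum_g\eta_g\,y_g^\T\Sigma_1y_g\le T\sum_g\eta_g\Big(\sum_ic_{gi}\sqrt{\omega_i}\Big)^2\le\frac{rT}8.
\]
Hence $\tr(D\Sigma_2)\ge(r-1-\frac r4-\frac r8)T\ge rT/4$, where we used $r\ge3$. Combining this with \eqref{eq:target} and \eqref{eq:D} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unitary}}\label{sec:barrier}

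Discard any zero matrices $A_i$, and then any groups with no positive entry. Append $-A_i$ to the list for each $i$, repeating the corresponding entries of $\alpha$. Domination is preserved, and now
\begin{equation}\label{eq:doubled}
\max_g\mu_g\le2e^q,\qquad\sum_g\mu_g\le2ne^q.
\end{equation}
We again write $k$ for the length of the list. It suffices to bound the numbers $x_i(U)=\ip{A_i}{U-\bar X}$ from above.

\subsubsection*{A barrier with two levels.}

For a vector of slacks $\gamma\in\R^k_{>0}$, define
\[
\theta_i=\frac1{\|A_i\|_F^2}\left(\frac{\sqrt q\,\rho_i}{\gamma_i}\right)^q,\qquad
b_{gi}=\frac{16}r\alpha_{gi}\theta_i,\qquad\Phi_g=\sum_ib_{gi}.
\]
Let $\Omega$ be the convex set on which every $\Phi_g$ is less than $1$. On $\Omega$, put
\[
F(\gamma)=\sum_g\varphi(\Phi_g(\gamma)),\qquad\varphi(t)=\frac t{1-t}.
\]
The inner level keeps the load small, and the outer level limits the number of groups that are close to their capacity.

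The function $F$ is smooth and convex. Domination implies that each $i$ has some $\alpha_{gi}>0$, so every partial derivative of $F$ is negative. For fixed $x\in\R^k$, the function $u\mapsto F(u\mathbf1-x)$ is defined on an open half-line, along which it decreases from $\infty$ to $0$. We can therefore define $u(x)$ by
\begin{equation}\label{eq:implicit}
F(u(x)\mathbf1-x)=r/8.
\end{equation}
The function $u$ is smooth by the implicit function theorem, and it satisfies $u(x)>\max_ix_i$. It is convex, because its epigraph is the convex set $\{(x,u):F(u\mathbf1-x)\le r/8\}$.

\subsubsection*{The value at the origin.}

Let $u_0=64\sqrt q\,n/r$. At $\gamma=u_0\mathbf1$ we have $\Phi_g=\frac{16n}r(\sqrt q/u_0)^q\mu_g$. Since $q\ge2$ and $e^2<8$,
\[
\left(\frac{e\sqrt q}{u_0}\right)^q=\left(\frac{er}{64n}\right)^q\le\frac{r^2}{512n^2}.
\]
By \eqref{eq:doubled}, it follows that $\Phi_g\le1/16$ and $\sum_g\Phi_g\le r/16$. Thus $F(u_0\mathbf1)\le r/8$, which means that $u(0)\le u_0$.

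\subsubsection*{The optimality conditions.}

Let $U$ be any second-order critical point of $u(x(U))$ on the unitary group, such as a minimizer. Write $x=x(U)$, and evaluate all quantities at $\gamma=u(x)\mathbf1-x$. Put
\[
c_{gi}=\frac{b_{gi}}{\gamma_i},\qquad h_g=\sum_ic_{gi},\qquad p_i=-\frac{\partial F}{\partial\gamma_i}=q\sum_g\varphi'(\Phi_g)c_{gi}.
\]
Then $\nabla u(x)=p/\bar p$, where $\bar p=\sum_ip_i=q\sum_g\varphi'(\Phi_g)h_g$. The first-order condition says that $S=U^*\sum_ip_iA_i$ is orthogonal to all skew-Hermitian matrices. So $S$ is Hermitian.

Fix a skew-Hermitian $K$, and differentiate \eqref{eq:implicit} twice along the curve $Ue^{sK}$. At $s=0$ we have $u'=0$, $u''\ge0$, $x_i'=Y_i:=\ip{A_i}{UK}$, and $\sum_ip_ix_i''=\ip S{K^2}$. We obtain $\bar p\,u''=\ip S{K^2}+\nabla^2F[Y,Y]$. Writing out the Hessian gives
\begin{equation}\label{eq:barrier-second}
-\ip S{K^2}\le q(q+1)\sum_g\varphi'(\Phi_g)\sum_i\frac{c_{gi}}{\gamma_i}Y_i^2+q^2\sum_g\varphi''(\Phi_g)\Big(\sum_ic_{gi}Y_i\Big)^2.
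\end{equation}

\subsubsection*{Averaging over damped rotations.}

We apply Lemma~\ref{lem:damped} with
\[
W=U^*\bar X,\qquad\eta_g=\frac{\sqrt q}{2n(1-\Phi_g)h_g}.
\]
The first condition in \eqref{eq:budget} holds by domination, because $\Lambda(\theta)\le\frac r{16}\max_g\Phi_g$. For the second, note that $\min\{1,t^q\}\le t$ for $t>0$, so that
\[
\omega_i\le2\|A_i\|_F^2\min\left\{1,\Big(\frac{\gamma_i}{\sqrt q\,\rho_i}\Big)^q\right\}\le\frac{2n}{\sqrt q}\,\gamma_i.
\]
By Cauchy--Schwarz,
\[
\Big(\sum_ic_{gi}\sqrt{\omega_i}\Big)^2\le\frac{2n}{\sqrt q}\Big(\sum_ib_{gi}\gamma_i^{-1/2}\Big)^2\le\frac{2n}{\sqrt q}\,\Phi_gh_g.
\]
The second sum in \eqref{eq:budget} is therefore at most $\sum_g\Phi_g/(1-\Phi_g)=r/8$, as required.

Now take expectations in \eqref{eq:barrier-second}. Since $(1-t)\varphi''(t)=2\varphi'(t)$, the lemma gives
\[
\frac r8\ip S{I-W}\le\frac{2n}{\sqrt q}\big(q(q+1)+2q^2\big)\sum_g\varphi'(\Phi_g)h_g\le8n\sqrt q\,\bar p.
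\]
On the other hand, $\ip S{I-W}=\sum_ip_ix_i=\bar p\,\ip{\nabla u(x)}x$. Hence $\ip{\nabla u(x)}x\le u_0$. By convexity of $u$,
\[
\max_ix_i<u(x)\le u(0)+\ip{\nabla u(x)}x\le2u_0\le\frac{700\sqrt q}\delta.\qquad\qed
\]

\subsection{Proof of Theorem~\ref{thm:stiefel}}

If $\delta n<12$, then any $X\in\St^{n,m}$ will do, since its error is at most $2m\le2n\sqrt{m/n}$.

Otherwise, pad $\bar X$ and the $A_i$ with zero columns to make them square, and multiply each $A_i$ by $\sqrt{n/m}$. The new matrices have $\rho_i\le1$, and they are dominated by a single group with $\alpha_i=n/m$. For this group, $\mu\le(k+1)/(nm)\le e^q$. Apply Theorem~\ref{thm:unitary} with $\F=\R$, and let $X$ consist of the first $m$ columns of $U$.\qed

\section{Uniformly Bounded Bases}\label{sec:bases}

This section treats constraints of rank one. For these, a single group is too crude, and we use one group for each row and each column of the product $BUC$.

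\subsection{Proof of Theorem~\ref{thm:flat}}

Every entry of $BUC$ has modulus at most $1$, so we may assume that $n\ge12$. Let $a_x^*$ be the rows of $B$, and let $b_y$ be the columns of $C$. Then
\[
\sum_xa_xa_x^*\preceq I,\qquad\sum_yb_yb_y^*\preceq I.
\]
In particular, all of these vectors have norm at most one, and $\sum_x\|a_x\|^2$ and $\sum_y\|b_y\|^2$ are at most $n$.

For each pair $(x,y)$, take the constraint matrix $\sqrt n\,a_xb_y^*$. When $\F=\C$, take its multiple by $\sqrt{-1}$ as well. The inner products of these matrices with $U$ are the real and imaginary parts of $\sqrt n\,(BUC)_{xy}$. A constraint $A$ of the pair $(x,y)$ satisfies
\[
AA^*=n\|b_y\|^2a_xa_x^*,\qquad A^*A=n\|a_x\|^2b_yb_y^*,\qquad\rho=\|a_x\|^2\|b_y\|^2.
\]
Give it weight $n\|b_y\|^2$ in the group of row $x$, weight $n\|a_x\|^2$ in the group of column $y$, and weight zero in all other groups. This array dominates, because $\|\sum_xt_xa_xa_x^*\|\le\max_xt_x$ for $t\ge0$, and likewise for the $b_y$.

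With $q=2$, the group of row $x$ has
\[
\mu_x\le\frac2n\|a_x\|^2\sum_y\|b_y\|^4\le2\|a_x\|^2,
\]
and similarly $\mu_y\le2\|b_y\|^2$. Thus $\max_g\mu_g\le2$ and $\sum_g\mu_g\le4n$. Theorem~\ref{thm:unitary}, with $\bar X=0$ and $\delta=1$, bounds the real and imaginary parts by $700\sqrt2$. This proves the first statement. For the second, let $B$ be an isometry onto the subspace and let $C=I$.\qed

\subsection{Proof of Corollary~\ref{cor:bases}}

Let $d=\dim_\C Y$ and $n=\dim H^0(Y,L^N)$. We need a standard sampling estimate, whose proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:sampling}
There is a constant $C_0$ such that, for all large $N$, there is a finite set $\mathcal Z\subseteq Y$ with
\[
\sup_Y|s|\le2\max_{z\in\mathcal Z}|s(z)|,\qquad\sum_{z\in\mathcal Z}|s(z)|^2\le C_0N^d\|s\|_{L^2}^2
\]
for every $s\in H^0(Y,L^N)$.
\end{lemma}

Identify $H^0(Y,L^N)$ isometrically with $\C^n$, and each fiber over $\mathcal Z$ isometrically with $\C$. By the lemma, the map $B:s\mapsto(C_0N^d)^{-1/2}(s(z))_{z\in\mathcal Z}$ has norm at most one. Theorem~\ref{thm:flat}, with $C=I$, gives an orthonormal basis $s_1,\dots,s_n$ such that
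\[
\sup_Y|s_j|\le2800\sqrt{C_0N^d/n}.
\]
Since $L$ is ample, the asymptotic Riemann--Roch theorem shows that $n/N^d$ tends to a positive limit \cite[Section 1.1]{Laz}. So the right side is bounded for large $N$. The finitely many remaining values of $N$ affect only the constant.

For the last statement, take the bundle $\mathcal O(1)$ on projective space with the Fubini--Study metric. The sections of its $N$th power are the homogeneous polynomials of degree $N$, with the norms that they have on the unit sphere. The Hardy space is the orthogonal sum of these spaces and the constants.\qed

\section{Algorithms and Lower Bounds}\label{sec:alg}

We first show that approximate second-order critical points suffice in the argument of Section~\ref{sec:proof-main}. We then give one construction that proves both parts of Theorem~\ref{thm:hard}.

\subsection{Proof of Theorem~\ref{thm:alg}}

We work in the model of Section~\ref{sec:model} and scale so that $w=1$. In the eigenvalue case, we also shift by a multiple of $I$, so that in both cases the spectrum lies in an interval of length one containing $0$.

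Round each eigenvalue toward zero to a multiple of $1/\nu$, and call the new orbit $\cM'$. Its width is at most one, and its distinct eigenvalues differ by at least $1/\nu$. Exchanging the two spectra while keeping the eigenvectors changes $f$ by at most $1$ in each coordinate.

The function $\Psi$ in \eqref{eq:softmax} depends on $\bar X$ only through $y=f(\bar X)$, so we can evaluate it. By the previous paragraph, some $\bar X'\in\conv\cM'$ satisfies $\Psi(\bar X')\le1+\beta^{-1}\ln h$.

\emph{The descent.} Let $\varepsilon=1/(7\nu^3)$. For $X\in\cM'$ and $K\in\fg$ with $\|K\|_F=1$, consider $\psi(s)=\Psi(e^{sK}Xe^{-sK})$. Its first three derivatives are bounded by some $R=O((1+\beta)^2\nu^3)$.

If some $K$ has $\psi'(0)\le-\varepsilon$, a step of length $\varepsilon/R$ decreases $\Psi$ by at least $\varepsilon^2/(2R)$. If some $K$ has $\psi''(0)\le-\varepsilon$, we choose its sign so that $\psi'(0)\le0$, and the same step decreases $\Psi$ by at least $\varepsilon^3/(3R^2)$. Such directions are found from the gradient and from the least eigenvector of the quadratic form $K\mapsto\psi''(0)$. Since $\Psi$ varies by at most $2\nu$ on $\cM'$, the descent stops after polynomially many steps.

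\emph{The final point.} At termination, $Z=-\nabla\Psi(X)$ satisfies $\|[X,Z]\|_F\le\varepsilon$, and \eqref{eq:second} holds with an additional term $\varepsilon\|K\|_F^2$ on the right. Let $Z'=\sum_PPZP$, where $P$ runs over the spectral projectors of $X$. Then $Z'\in\cV$ commutes with $X$, and
\[
\|Z'\|\le1,\qquad\|Z-Z'\|_F\le\nu\varepsilon.
\]
Apply Lemma~\ref{lem:curves} to $X$ and $Z'$. Using $\|[K,[K,X]]\|_F\le4\|K\|_F^2$ and $\sum_l\|K_l\|_F^2\le\nu^2$, we obtain
\[
\ip{Z'}{\bar X'-X}\le2+4\beta+\nu^2\varepsilon+4\nu^3\varepsilon.
\]
Replacing $Z'$ by $Z$ costs at most $2\nu^{3/2}\varepsilon$, so $\ip Z{\bar X'-X}\le3+4\beta$. By convexity, $\Psi(X)\le4+4\sqrt{\ln h}$. Restoring the original spectrum adds at most $1$ to the error.\qed

\subsection{Proof of Theorem~\ref{thm:hard}}

We use the following form of the PCP theorem \cite[Proposition 2.1.2]{Feige}. Consider formulas in which each clause has three variables and each variable occurs in five clauses. For some $\eta>0$, it is NP-hard to distinguish satisfiable formulas from those in which every assignment violates at least an $\eta$ fraction of the clauses. We call the latter formulas \emph{far}.

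\emph{An affine space.} Represent truth values by $\pm1$. For a clause with literals $\ell_1,\ell_2,\ell_3$, introduce two new variables $t,t'$ and the equation
\[
\ell_1+\ell_2+\ell_3-t-t'=1.
\]
Signs $t,t'$ solving it exist exactly when the clause is satisfied. Let $b$ be the total number of variables, and let $n=2b$. The number of clauses is then $5n/26$. Define
\[
\mathcal L=\{\Diag(u,-u):u\in\R^b\text{ solves all the equations}\}.
\]
Setting the original variables to $0$ and the new ones to $-1/2$ gives a point $\bar X\in\mathcal L\cap\frac12\conv\cM$. If the formula is satisfiable, then $\mathcal L$ meets $\cM$.

Suppose that the formula is far, and let $\Diag(u,-u)\in\mathcal L$. The signs of $u$ violate an $\eta$ fraction of the clauses, and they miss each corresponding equation by at least $2$. Each such equation therefore contains a variable with $\big||u_j|-1\big|\ge2/5$. There are at least $\eta n/26$ such variables. The columns of any $X\in\cM$ are unit vectors, so
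\begin{equation}\label{eq:far}
\dist_F(X,\mathcal L)^2\ge\eta n/200\qquad\text{for all }X\in\cM.
\end{equation}

\emph{Random constraints.} Let $\mathcal W$ be the orthogonal complement of $\mathcal L-\bar X$, taken in $\R^{n\times n}$ or in the symmetric matrices according to the choice of $\cM$. Draw $n^4$ independent standard Gaussian vectors $G_i$ in $\mathcal W$.

A standard Gaussian $n\times n$ matrix has expected operator norm at most $2\sqrt n$ \cite[Section 7.3]{Vershynin}. By Jensen's inequality, the same holds for $G_i$. Gaussian concentration then shows that all $\|G_i\|\le4\sqrt n$, and hence all $\|G_i\|_F\le4n$, except with probability $n^4e^{-2n}$.

For a fixed unit vector $H\in\mathcal W$ and large $n$, the event $\ip{G_i}H\ge\sqrt{\ln n}$ has probability at least $1/n$. It fails for all $i$ with probability at most $e^{-n^3}$. The unit sphere of $\mathcal W$ has a $\frac1{4n}$-net with at most $(9n)^{n^2}$ points. So with probability tending to one,
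\begin{equation}\label{eq:norming}
\max_i\ip{G_i}H\ge(\sqrt{\ln n}-1)\|H\|_F\qquad\text{for all }H\in\mathcal W.
\end{equation}

Round each $G_i$ to a rational point of $\mathcal W$ within distance $1/n$, and divide by $\lceil5\sqrt n\rceil$. This gives matrices $A_i$ with $\|A_i\|\le1$. Put $y=f(\bar X)$, and note that $f$ equals $y$ on all of $\mathcal L$.

If the formula is satisfiable, then $y\in f(\cM)$. If it is far, apply \eqref{eq:norming} to the projection of $X-\bar X$ onto $\mathcal W$. By \eqref{eq:far}, every $X\in\cM$ has $\|f(X)-y\|_\infty\ge c\sqrt{\ln k}$, where $c>0$ depends only on $\eta$. This proves the first part. An algorithm as in the second part would distinguish satisfiable formulas from far ones in randomized polynomial time.\qed

\section{Discussion and Future Directions}

Exact hidden convexity of a linear inverse spectral problem depends on the subspace spanned by the constraints. We have seen that approximate convexity does not, and we have determined the worst-case error up to a constant factor. Several questions remain open.

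\paragraph{Exact feasibility} Our matrices have exactly the prescribed spectrum, but they satisfy the linear constraints only approximately. Is there an absolute constant $C$ such that $y\in f(\cM)$ whenever the cube of radius $Cw$ around $y$ lies in $\conv f(\cM)$? A proof might combine our estimates with the degree argument of \cite{CDRS}.

\paragraph{Constant error on other orbits} Theorem~\ref{thm:main} covers every spectrum, whereas we removed the logarithm only for Stiefel manifolds and unitary groups. It would be useful to have the corresponding statement for $\cM_\lambda$. We also have not analyzed the running time of descent for the barrier of Section~\ref{sec:barrier}.

\paragraph{Operator loads} Theorem~\ref{thm:unitary} controls the load through finitely many linear forms. We do not know whether the assumptions $\|A_i\|_F^2\le n$ and $\Lambda(\mathbf1)\le n^2$ alone give a bounded error. Such a theorem would contain both the square case of Theorem~\ref{thm:stiefel} with $n^2$ constraints and the case $p,p'=O(n)$ of Theorem~\ref{thm:flat}.

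\appendix
\section{Proof of a Standard Lemma}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:sampling}]
Fix a Riemannian metric on $Y$. All constants below are independent of $N$, of the point and of the section.

By compactness, each $z\in Y$ is the center of a holomorphic coordinate ball of a fixed radius, on which distances and volumes are distorted by at most a fixed factor. On this ball, choose a holomorphic frame $e$ of $L$, and write $|e|^2=\exp(-\phi)$. Multiplying $e$ by the exponential of an affine holomorphic function removes the constant and linear terms of $\phi$. We may thus assume that $|\phi(\zeta)|\le C_1|\zeta|^2$.

Write $s=g\,e^{\otimes N}$ with $g$ holomorphic. For large $N$, the ball $|\zeta|\le N^{-1/2}$ lies in the chart, and on it $|s|^2/|g|^2$ lies between $\exp(-C_1)$ and $\exp(C_1)$. The mean value inequality for $|g|^2$ gives
\begin{equation}\label{eq:mean}
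|s(z)|^2\le C_2N^d\int_{B(z,\,C_2/\sqrt N)}|s|^2.
\end{equation}

Now let $z$ be a point where $|s|$ attains its maximum $M$. Then $|g(0)|=M$, and $|g|\le\exp(C_1/2)M$ on the same coordinate ball. By the Schwarz lemma,
\[
|g(\zeta)-g(0)|\le2\exp(C_1/2)\,M\sqrt N\,|\zeta|.
\]
Hence there is a constant $\varepsilon>0$ such that $|s|\ge M/2$ within distance $\varepsilon/\sqrt N$ of $z$.

Let $\mathcal Z$ be a maximal $\varepsilon/\sqrt N$-separated subset of $Y$. Maximality gives the first inequality of the lemma. By comparing volumes, each point of $Y$ lies in a bounded number of the balls $B(z,C_2/\sqrt N)$ with $z\in\mathcal Z$. Summing \eqref{eq:mean} over $\mathcal Z$ gives the second inequality.
\end{proof}

\end{document}
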